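# A central limit theorem for Euclidean minimal matching in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the length of the minimum perfect matching of $n$ independent uniform points in $[0,1]^d$ satisfies a central limit theorem for every $d\ge3$, and that its variance is asymptotic to $\sigma_d^2n^{1-2/d}$ with $\sigma_d>0$. Previously this was known only in the plane. Following Last and Penrose's treatment of the lilypond model, we compare the solutions for two exterior configurations and study the alternating chains along which they disagree.

## 1. Introduction

Let $U_1,U_2,\dots$ be independent and uniform in $[0,1]^d$, and let $0<p\le1$. For even $n$, put
$$L_n=\min_M\sum_{\{i,j\}\in M}|U_i-U_j|^p,$$
where $M$ ranges over the perfect matchings of $\{1,\dots,n\}$. For odd $n$, first add the origin to the sample. The case $p=1$ is the classical minimal matching problem.

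### Previous results

For $p=1$ and $d\geq2$, the law of large numbers $L_n\sim\beta n^{1-1/d}$ is classical [R, Y]. The central limit theorem for minimal matching is among the open problems in [C14, Section 5]. Chatterjee [C19] proved lower bounds on the fluctuations for a class of sampling densities. The two strongest results are recent.

* Variance bounds of the sharp order $n^{1-2/d}$ are proved for all $d\ge2$ in [V].
* Su [Su] proved the central limit theorem and convergence of the variance for $d=2$. He also treats the planar travelling salesman problem and non-uniform samples.

Su's method relies on the fact that, in a square of side $\ell$ at unit intensity, the effect of the boundary and the size of the fluctuations are both $O(\ell)$. For $d\ge3$ the boundary bound $\ell^{d-1}$ is much larger than the fluctuation scale $\ell^{d/2}$. To our knowledge, neither a limit law nor convergence of the rescaled variance was known for any $d\ge3$.

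### The new result

**Theorem 1.** *Let $d\ge2$ and $0<p\le1$ satisfy $2p<d$, and put $\gamma=1-2p/d$. There is $\sigma^2=\sigma^2(d,p)\in(0,\infty)$ such that*
$$n^{-\gamma}\operatorname{Var}L_n\to\sigma^2,\qquad n^{-\gamma/2}(L_n-\mathbb EL_n)\Rightarrow \mathcal N(0,\sigma^2).$$
*The same holds for a Poisson number of points with mean $n$, with $\sigma^2$ replaced by $\sigma^2+(1-p/d)^2\beta^2$, where $\beta=\lim n^{p/d-1}\mathbb EL_n$.*

The theorem covers $p=1$ in every dimension $d\ge3$. The condition $2p<d$ excludes only $(d,p)=(2,1)$, which is Su's case. For odd $n$, leaving out one point instead of adding the origin changes $L_n$ by at most $d^{p/2}$, so the theorem also holds with that convention. We do not obtain a rate of convergence.

### Method

Last and Penrose [LP, Lemma 2.2] compare the lilypond systems for two exterior configurations. They show that a disagreement propagates along a chain whose links come alternately from the two systems. Control of these chains, together with "fences" against long connections, gives stabilization and hence a central limit theorem. We follow this plan.

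Lilypond chains have decreasing links and are therefore short. Alternating chains of optimal matchings have no such monotonicity, and we do not show that they are short. We prove two substitutes.

1. A typical region of bounded size meets **at most one** chain (Section 3).
2. A single chain can be switched at a cost far below the fluctuation scale. As a result, the exterior does not affect the mean response to a local change (Section 4).

These give stabilization in $L^2$ (Section 5), from which Theorem 1 follows (Section 6).

Several other ideas have precedents. Krishnan and Ray [KR] use disagreement paths for the lattice monomer–dimer ground state, where vertices may be left unmatched. Playing a deterministic bound against random fluctuations goes back to Aizenman and Wehr [AW]. Selection of a good scale, conditioning on cell parities, approximation by independent cells, and de-Poissonization through a window of sample sizes all appear in [Su]. We prove what we need of these.

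## 2. Preliminaries

Write $c(x,y)=|x-y|^p$, which is a metric. A *configuration* is a finite family of points, with repetitions allowed, and unions count multiplicity. For a configuration $\xi$ of even size, $F(\xi)$ is the minimal cost of a perfect matching. For a multigraph $H$, $w(H)$ is the total cost of its edges. Constants $C$ depend only on $d,p$ unless stated otherwise.

### 2.1 Deterministic bounds

The odd-degree vertices of a multigraph can be paired by edge-disjoint paths. Hence
$$F(\text{odd-degree vertices of }H)\le w(H).\tag{1}$$
Apply this to the union of optimal matchings of $\xi\cup\zeta$ and of $\zeta\cup\zeta'$. Whenever $\xi\cup\zeta$ and $\xi\cup\zeta'$ are even, we get
$$|F(\xi\cup\zeta)-F(\xi\cup\zeta')|\le F(\zeta\cup\zeta').\tag{2}$$

The next lemma plays the role of a fence.

**Lemma 2.** *Let $W$ be a cube of side $\ell$, and let $0<h\le\ell$. In any optimal matching, at most $C(\ell/h)^{d-1}$ points of $W$ at distance at least $h$ from $\partial W$ have a partner outside the interior of $W$.*

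*Proof.* We first show that a set of diameter at most $r$ contains at most $C$ points whose partners are at distance more than $2^{1/p}r$.

Otherwise, by pigeonhole on directions, there are two such points $u,v$, with partners $u+a$ and $v+b$, such that $|a|\ge|b|$ and $\big|a/|a|-b/|b|\big|\le1$. Then $|a-b|\le|a|$. The two edges are distinct. Replacing them by $\{u,v\}$ and $\{u+a,v+b\}$ gives cost at most
$$r^p+(r+|a|)^p\le 2r^p+|a|^p<|a|^p+|b|^p,$$
contradicting optimality.

The part of $W$ at distance between $2^jh$ and $2^{j+1}h$ from $\partial W$ is covered by $C(\ell/(2^jh))^{d-1}$ sets of diameter $2^{j-1-1/p}h$. Sum over $j\ge0$. ∎

### 2.2 Boundary conditions

Let $\operatorname{par}\xi=|\xi|\bmod2$. A *boundary condition* for a cube $B$ is a pair $\tau=(\tau_0,\tau_1)$ of configurations outside the interior of $B$, with $\operatorname{par}\tau_a=a$. For $\xi$ in $B$, put
$$F^\tau(\xi)=F(\xi\cup\tau_{\operatorname{par}\xi}).$$
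We write $F_B^\circ$ for the case where $\tau_0$ is empty and $\tau_1$ is the lowest corner of $B$.

This class is closed under conditioning. If we freeze the points outside a subcube $W$, then $F^\tau$ becomes $F^{\tilde\tau}$ for a boundary condition $\tilde\tau$ of $W$.

Our main estimate is the following form of stabilization.

**Theorem 3.** *Let $\mathcal P_t$ be a Poisson process of intensity $t$ in $[0,1]^d$. As $t\to\infty$,*
$$v(t):=t^{-\gamma}\sup_{\tau,\tau'}\mathbb E\operatorname{Var}\big(F^\tau(\mathcal P_t)-F^{\tau'}(\mathcal P_t)\,\big|\operatorname{par}\mathcal P_t\big)\longrightarrow0.$$

From now on $B=[0,k]^d$ with $k$ an integer, and $X$ is a Poisson process of intensity $\lambda\ge1$ in $B$. For an integer $\ell$, an *$\ell$-cube* is a cube of the grid $\ell\mathbb Z^d$ contained in $B$. We fix deterministic boundary conditions $\tau,\tau'$ for $B$. Let $M,M'$ be matchings attaining $F^\tau(X)$ and $F^{\tau'}(X)$.

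### 2.3 Alternating chains

For $y\ne z$, the function $x\mapsto c(x,z)-c(x,y)$ is real analytic and nonconstant on the connected set $\mathbb R^d\setminus\{y,z\}$. Therefore
$$\text{every level set of }c(\cdot,z)-c(\cdot,y)\text{ is Lebesgue null.}\tag{3}$$
The best matching that pairs $x$ with $y$ costs $c(x,y)$ plus a term not depending on the position of $x$. So, almost surely, the location of the partner of each point of $X$ is the same in all optimal matchings.

Call a point of $X$ *disputed* unless it has the same partner in $M$ and $M'$ and this partner belongs to $X$. Let $D$ be the graph on the disputed points whose edges are the edges of $M\triangle M'$ with both ends in $X$. Each vertex of $D$ meets at most one edge of each matching.

For a set $A$ of edges of $D$, let $\partial A$ be its set of vertices of degree one, and put
$$S(A)=w(A\cap M')-w(A\cap M).$$
Adding an optimal matching of $\partial A$ to $M\triangle A$ makes every degree odd. By (1), $w(M)\le w(M)+S(A)+F(\partial A)$. The same argument applies to $M'$, so
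$$|S(A)|\le F(\partial A).\tag{4}$$
A cycle $A$ in $D$ would have $S(A)=0$, which has probability zero by (3). Thus the components of $D$ are alternating paths, possibly single vertices.

For an $\ell$-cube $W$, Lemma 2 with $h=1$ gives
$$\mathbb E\,\#\{x\in X\cap W:\text{ some partner of }x\text{ is not in }X\cap W\}\le C\lambda\ell^{d-1}.\tag{5}$$
Every component of the induced graph $D[W]$ ends at such a point. Hence (5) also bounds the expected number of these components.

## 3. A typical region meets at most one chain

Call a cube *split* if it contains disputed points from two different components of $D$.

**Proposition 4.** *Fix an integer $\rho\ge1$ and $\lambda_0<\infty$. As $k\to\infty$, the expected number of split $\rho$-cubes is $o(k^d)$, uniformly in $\tau,\tau'$ and $\lambda\in[1,\lambda_0]$.*

The idea is that many split cubes would let us join a bounded number of long pieces of chains into a circuit, using short jumps. By (4), the alternating sum around the circuit would be bounded. We show that this sum has too much conditional randomness to be bounded.

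*Proof.* Fix $\varepsilon>0$. It suffices to find one multiple $k_0$ of $\rho$ such that, for $k=k_0$, the expected number is at most $4\varepsilon k^d$ for all $\tau,\tau',\lambda$. Indeed, for large $k$ the $k_0$-cubes cover all but $o(k^d)$ of $B$. Condition on the points outside one of them. A $\rho$-cube in it that is split for the original problem is also split for the conditioned problem.

We shall choose integers $\rho\mid\ell_0\mid\ell_1\mid\cdots\mid\ell_J$ and take $k=\ell_J$. The parameters are chosen in the order
$$\ell_0,\quad\delta,\quad(q,\eta),\quad J,\quad\ell_1,\dots,\ell_J.$$

Generate $X$ by first sampling the counts in the $\rho$-cubes, and then placing labelled points $X_i$ independently and uniformly in their cubes. Let $\mathcal G$ be the discrete $\sigma$-field recording the counts and the labels of the two partners of every point. A partner outside $X$ is recorded only as "exterior". Thus $\mathcal G$ determines the labelled graph $D$, and the $\rho$-cube and $\ell_j$-cubes containing each label.

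**Step 1: most disputed points retain randomness.** Call a disputed label $i$ *eligible* if both its partners are points of $X$ in its own $\ell_0$-cube. By (5), we can choose $\ell_0$ so that the expected number of ineligible disputed labels is at most $\varepsilon k^d$.

For eligible $i$, put
$$\phi_i=c(X_i,X_{M'(i)})-c(X_i,X_{M(i)}),$$
and put $\phi_i=0$ otherwise. Then $|\phi_i|\le K:=(\sqrt d\,\ell_0)^p$. Let $X_{-i}$ denote all positions other than $X_i$, and let
$$V_i=\operatorname{Var}(\phi_i\mid\mathcal G,X_{-i}).$$

Fix the counts and $X_{-i}$, and let $\Lambda$ be the $\rho$-cube of $i$. Let $y\neq z$ be other points of $X$ in the $\ell_0$-cube of $i$. Let $E_{yz}\subset\Lambda$ be the set of positions of $X_i$ for which its partners in $M,M'$ are $y,z$ respectively.

The remainder of $M$ is an optimal matching of the configuration with $X_i$ and $y$ removed, so it can be taken to be the same throughout $E_{yz}$. The same holds for $M'$. Hence the data in $\mathcal G$ are almost everywhere constant on $E_{yz}$. On the event $X_i\in E_{yz}$, the law of $X_i$ given $(\mathcal G,X_{-i})$ is therefore uniform on $E_{yz}$.

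With $U$ uniform in $\Lambda$, put
$$\theta_\delta(y,z)=\sup_{b\in\mathbb R}\mathbb P\big(|c(U,z)-c(U,y)-b|\le2\sqrt\delta\big).$$
By (3), $\theta_\delta(y,z)\to0$ as $\delta\to0$. If $V_i<2\delta$ on $E_{yz}$, Chebyshev's inequality gives $|E_{yz}|/|\Lambda|\le2\theta_\delta(y,z)$. Summing over $i,y,z$ with the Mecke formula,
$$\mathbb E\,\#\{i\text{ eligible}:V_i<2\delta\}\le2\lambda_0^3k^d\max_{\Lambda\subset W_0}\int_{W_0}\!\int_{W_0}\theta_\delta(y,z)\,dy\,dz,$$
where $W_0=[0,\ell_0]^d$. By dominated convergence, we can choose $\delta>0$ so that this is at most $\varepsilon k^d/2$.

If $\mathbb E[V_i\mid\mathcal G]<\delta$, then $\mathbb P(V_i<2\delta\mid\mathcal G)\ge1/2$. So the expected number of eligible labels violating
$$\mathbb E[V_i\mid\mathcal G]\ge\delta\tag{6}$$
is at most $\varepsilon k^d$.

**Step 2: choosing a scale.** Put $K_1=2d(\sqrt d\,\rho)^p$. Choose an integer $q$ and $\eta>0$ with
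$$K_1^2(4K^2/q+2K\eta)<\delta^2.\tag{7}$$
Then choose an integer $J\ge\lambda_0K^2/(\varepsilon\eta^2)$.

Let $\mathcal F_{i,j}$ be generated by $\mathcal G$ and the positions of all points other than $i$ in the $\ell_j$-cube of $i$. Put
$$Z_{i,j}=\phi_i-\mathbb E[\phi_i\mid\mathcal F_{i,j}].$$
Then $|Z_{i,j}|\le2K$ and $\mathbb E[Z_{i,j}^2\mid\mathcal G]\ge\mathbb E[V_i\mid\mathcal G]$. By orthogonality of martingale increments,
$$\sum_{j=0}^{J-1}\mathbb E[(Z_{i,j+1}-Z_{i,j})^2\mid\mathcal G]\le K^2.$$
Hence, however $\ell_1,\dots,\ell_J$ are chosen, there is a deterministic $j<J$ for which the expected number of labels violating
$$\mathbb E[(Z_{i,j+1}-Z_{i,j})^2\mid\mathcal G]\le\eta^2\tag{8}$$
is at most $\varepsilon k^d$. Fix this $j$.

Call a label *good* if it is eligible and satisfies (6) and (8). Goodness is $\mathcal G$-measurable. The expected number of disputed labels that are not good is at most $3\varepsilon k^d$.

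**Step 3: a forbidden structure.** Let $W$ be an $\ell_{j+1}$-cube. We claim that almost surely no edge set $A$ of $D[W]$ has both of the following properties.

* (a) $\partial A$ consists of at most $2d$ pairs, each pair lying in one $\rho$-cube.
* (b) There are $q$ good labels of degree two in $A$ that lie in distinct $\ell_j$-cubes.

Suppose that such an $A$ exists on an atom of $\mathcal G$ of positive probability. Fix $A$ and the $q$ labels, and take expectations conditionally on this atom. By (4) and (a), $|S(A)|\le K_1$. Write $Z_i=Z_{i,j+1}$.

For each chosen $i$, the variable $S(A)-\phi_i$ depends only on the other positions in $W$, so it is $\mathcal F_{i,j+1}$-measurable. Hence
$$\mathbb E[S(A)Z_i]=\mathbb E[\phi_iZ_i]=\mathbb EZ_i^2\ge\delta.$$
Let $i'\ne i$ be another chosen label. The variable $Z_{i,j}$ depends only on positions in the $\ell_j$-cube of $i$, which lies in $W$ and does not contain $i'$. Thus $\mathbb E[Z_{i,j}Z_{i'}]=0$, and (8) gives $|\mathbb E[Z_iZ_{i'}]|\le2K\eta$. By Cauchy–Schwarz,
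$$q^2\delta^2\le\Big(\mathbb E\Big[S(A)\sum_iZ_i\Big]\Big)^2\le K_1^2(4K^2q+2K\eta q^2).$$
This contradicts (7) and proves the claim.

**Step 4: counting.** Let $\kappa_W$ be the number of components of $D[W]$. Let $\nu_W$ be the number of split $\rho$-cubes in $W$ all of whose disputed points are good. In each of these cubes choose two points from different components of $D$. Call this pair a *link*, and call its two points *marked*.

Put $T_j=q(\ell_j/\rho)^d$. Marked points on one component lie in distinct $\rho$-cubes, so any $T_j$ of them occupy at least $q$ distinct $\ell_j$-cubes.

Say that two links *conflict* if they have marked points on the same component of $D[W]$ with fewer than $T_j$ marked points strictly between them. Each link conflicts with at most $4T_j$ others. We can therefore select at least $\nu_W/(5T_j)$ links with no conflicts.

Let $\Gamma$ be the multigraph whose vertices are the components of $D[W]$ and whose edges are the selected links. It has no loops. Suppose it has a cycle of length between $2$ and $2d$. In each component on the cycle, take the subpath between the two marked points used by the cycle. The union of these subpaths satisfies (a). It satisfies (b) because the links do not conflict. This contradicts Step 3.

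So $\Gamma$ is simple and has girth greater than $2d$. Such a graph on $\kappa$ vertices has at most $2\kappa^{1+1/d}$ edges (the Moore bound). Indeed, otherwise it has a subgraph of minimum degree greater than $\kappa^{1/d}+1$. The non-backtracking walks of length $d$ from one vertex of this subgraph would then have more than $\kappa$ distinct endpoints.

Consequently $\nu_W\le10T_j\kappa_W^{1+1/d}$. Also $\nu_W\le\ell_{j+1}^d$. Taking a weighted geometric mean of these bounds and using (5),
$$\mathbb E\nu_W\le10T_j\,\ell_{j+1}^{d/(d+1)}\,\mathbb E\kappa_W\le C\lambda_0T_j\,\ell_{j+1}^{\,d-1/(d+1)}.$$
Choose $\ell_1,\dots,\ell_J$ successively so that the right side is at most $\varepsilon\ell_{j+1}^d$ for every $j<J$. This choice does not depend on $\tau,\tau',\lambda$.

Summing over $W$, and adding the cubes containing a disputed point that is not good, gives the bound $4\varepsilon k^d$. ∎

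## 4. The mean local response does not depend on the exterior

For a unit cube $Q$ of the grid, put $X_Q=X\cap Q$, $N_Q=|X_Q|$ and $\pi_Q=\operatorname{par}X_Q$. Let $\pi=(\pi_Q)_Q$. Given $\pi$, the $X_Q$ are independent. Put $G=F^\tau-F^{\tau'}$.

**Proposition 5.** *As $k\to\infty$, uniformly in $\tau,\tau'$ and $\lambda\in[1,\lambda_0]$,*
$$\sum_Q\mathbb E\operatorname{Var}\big(\mathbb E[G(X)\mid X_Q,\pi]\,\big|\,\pi\big)=o(k^d).$$

*Proof.* For a configuration $\xi$ in $Q$ of parity $\pi_Q$, define the $\pi$-dependent function
$$g_Q(\xi)=\mathbb E\big[G((X\setminus X_Q)\cup\xi)\mid\pi\big].$$
Identify $Q$ with $[0,1]^d$. Let $O_n$ be the set of $n$-tuples of distinct points of $(0,1)^d$. It is open, and it is connected since $d\ge2$.

Fix $n\ge1$, a coordinate vector $e\in\mathbb R^d$, and $\psi\in C_c^\infty(O_n)$. Let $\partial$ denote differentiation in the first point in direction $e$. For a function $g$ on configurations of the same parity as $n$, put
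$$b(g)=\int_{O_n}g\,\partial\psi.$$
For a function on configurations of the other parity, put $b(g)=0$. We first prove
$$\sum_Q\mathbb E|b(g_Q)|=o(k^d).\tag{9}$$
In Steps 1 and 2, constants may depend on $n,\psi,\lambda_0$.

**Step 1: reformulation.** Order the points in each unit cube uniformly at random. If $N_Q=n$, let $x_Q$ be the first point in $Q$, let $y_Q$ be its partner in $M$, and put
$$R_Q^\tau(X)=\psi(X_Q)\,\partial c(x_Q,y_Q).$$
Otherwise put $R_Q^\tau=0$. Define $R_Q^{\tau'}$ in the same way using $M'$.

On the support of $\psi$, the point $x_Q$ is at distance bounded below from all other points, including those outside $Q$. So $|R_Q^\tau|\le C$.

With the points outside $Q$ fixed, $F^\tau$ is a minimum of finitely many smooth functions on $O_n$, and $\partial F^\tau=\partial c(x_Q,y_Q)$ almost everywhere. Integration by parts gives
$$\mathbb E[R_Q^\tau-R_Q^{\tau'}\mid\pi]=-\mathbb P(N_Q=n\mid\pi)\,b(g_Q).$$
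The probability here is bounded below when $n\equiv\pi_Q\pmod 2$. Let $\epsilon_Q=\epsilon_Q(\pi)\in\{-1,1\}$ be the sign of the left side. For (9), it suffices to show
$$\sum_Q\mathbb E\big[\epsilon_Q(R_Q^\tau-R_Q^{\tau'})\big]\le o(k^d).\tag{10}$$

**Step 2: switching the chain.** Take a large integer $\rho$ and a $\rho$-cube $\Lambda$. Put
$$R^\tau=\sum_{Q\subset\Lambda}\epsilon_QR_Q^\tau,\qquad s=\rho^{p/2-3d/4},$$
and define $R^{\tau'}$ likewise. Since $2p<d$,
$$s\rho^{d/2}=\rho^{p-d}/s=\rho^{p/2-d/4}\longrightarrow0\quad\text{as }\rho\to\infty.\tag{11}$$

Obtain $X^s$ from $X$ by moving $x_Q$ to $x_Q+s\epsilon_Q\psi(X_Q)e$ in every $Q\subset\Lambda$ with $N_Q=n$. For large $\rho$, this map is a diffeomorphism of $O_n$ with Jacobian $1+O(s)$. It preserves all counts, and hence the signs $\epsilon_Q$.

Given the counts, the density of the law of $X^s$ with respect to that of $X$ is a product of at most $\rho^d$ independent factors. Each has mean one and variance $O(s^2)$. Therefore
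$$d_{\rm TV}(X^s,X)\le\big((1+Cs^2)^{\rho^d}-1\big)^{1/2}\le Cs\rho^{d/2}.\tag{12}$$

Write $w_0,w_s$ for the costs of a labelled graph before and after the move. Let $M^s$ attain $F^\tau(X^s)$. Edges at moved points have lengths bounded below, so Taylor's formula gives
$$F^\tau(X^s)-F^\tau(X)\ge w_s(M^s)-w_0(M^s)\ge sR^\tau(X^s)-Cs^2\rho^d.\tag{13}$$

Suppose that $\Lambda$ is not split for $X$. Then all its disputed points lie on one path of $D$. Let $u,v$ be the first and last of them along this path, and let $A$ be the subpath between them. The subpath may leave $\Lambda$. Let $H$ be $M\triangle A$ together with an extra edge $uv$. If $\Lambda$ has at most one disputed point, take $H=M$.

Every degree in $H$ is one or three. By (4),
$$w_0(H)\le F^\tau(X)+C\rho^p.$$
With at most two exceptions, each point of $X\cap\Lambda$ has exactly one neighbour in $H$, and this is its partner in $M'$. By (1) and Taylor's formula,
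$$F^\tau(X^s)\le w_s(H)\le F^\tau(X)+C\rho^p+sR^{\tau'}(X)+Cs^2\rho^d.\tag{14}$$
The exceptional points contribute $O(s)$, which is absorbed in $C\rho^p$.

Combining (13) and (14), whenever $\Lambda$ is not split,
$$R^\tau(X^s)\le R^{\tau'}(X)+C(\rho^p/s+s\rho^d).$$
Both statistics are always bounded by $C\rho^d$. Taking expectations and using (11) and (12),
$$\mathbb E[R^\tau(X)-R^{\tau'}(X)]\le C\rho^d\big(\mathbb P(\Lambda\text{ is split})+\rho^{p/2-d/4}\big).$$
Sum over $\Lambda$, noting that only $O(\rho k^{d-1})$ unit cubes lie in no $\rho$-cube. Let $k\to\infty$ using Proposition 4, and then let $\rho\to\infty$. This proves (10), and hence (9).

**Step 3: compactness.** For $a\in\{0,1\}$, let $\mathcal K_a$ be the set of functions $g$ on configurations of parity $a$ in $[0,1]^d$ such that
$$|g(\xi\cup\zeta)-g(\xi\cup\zeta')|\le2F(\zeta\cup\zeta'),$$
normalized by $g(\varnothing)=0$ if $a=0$ and by $g(\{0\})=0$ if $a=1$.

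These functions satisfy $|g(\xi)|\le C(|\xi|+1)$ and are equicontinuous for each cardinality. By Arzelà–Ascoli, $\mathcal K=\mathcal K_0\sqcup\mathcal K_1$ is compact under uniform convergence for each cardinality. The functionals $b$ are continuous on $\mathcal K$, and so is
$$\Phi(g)=\sum_{n\equiv a\ (\mathrm{mod}\ 2)}\frac{\lambda_0^n}{n!}\sup_{|\xi|=n}g(\xi)^2\qquad(g\in\mathcal K_a).$$

Suppose that $b(g)=0$ for all choices of $n,e,\psi$. By symmetry of $g$, its distributional gradient vanishes on each $O_n$ of the relevant parity. So $g$ is constant for each cardinality. Also $g(\xi\cup\{x,x\})=g(\xi)$, so $g=0$.

For $\varepsilon>0$, the compact set $\{\Phi\ge\varepsilon\}$ is therefore covered by finitely many open sets $\{b_m\ne0\}$. It follows that
$$\Phi\le\varepsilon+C_\varepsilon\sum_m|b_m|\quad\text{on }\mathcal K.$$
By (2), subtracting a constant puts $g_Q$ in $\mathcal K$, and this does not change $b(g_Q)$. Each parity has probability at least $1/3$, so after this normalization $\operatorname{Var}(g_Q(X_Q)\mid\pi)\le3\Phi(g_Q)$. Sum over $Q$, apply (9) to each $b_m$, and let $\varepsilon\to0$. ∎

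## 5. Proof of Theorem 3

We first control the randomness in the parities.

**Lemma 6.** *For all $k,\lambda\ge1$ and all $\tau$, with $C$ independent of $\lambda$,*
$$\big\|\mathbb E[F^\tau(X)\mid\pi]-\mathbb E[F^\tau(X)\mid\operatorname{par}X]\big\|_4\le Ck^{d/2},\tag{15}$$
$$\big\|\mathbb E[F_B^\circ(X)\mid\pi]-\mathbb EF_B^\circ(X)\big\|_4\le Ck^{d/2}.\tag{16}$$

*Proof.* Let $N^0,N^1$ be Poisson variables with parameter $\mu$, conditioned to be even and odd respectively. For even $m$, the ratio $\mathbb P(N^1+1=m)/\mathbb P(N^0=m)$ is proportional to $m$. So we can couple them with $N^0\le N^1+1$. Since
$$\mathbb EN^1-\mathbb EN^0=\mu(\coth\mu-\tanh\mu)\le1,$$
this coupling has $\mathbb E|N^1-N^0|\le3$. Thus the even and odd conditionings of a Poisson process in a cube can be coupled to differ by at most three points on average.

By (2), $h(\pi)=\mathbb E[F^\tau(X)\mid\pi]$ therefore changes by at most $C$ when the parities of two adjacent unit cubes are both flipped.

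List the unit cubes as $Q_1,\dots,Q_m$, where $m=k^d$, with consecutive cubes adjacent. Put $z_j=\pi_{Q_1}+\dots+\pi_{Q_j}\bmod2$, so that $z_m=\operatorname{par}X$. Changing one $z_j$ with $j<m$ flips two adjacent parities, and so changes $h$ by at most $C$.

A Poisson variable of mean at least one has each parity with probability at least $1/3$. Hence, given $z_m$, the sequence $(z_j)_{j<m}$ is a Markov chain whose transition probabilities are all at least $1/9$. Two continuations from different values of $z_j$ can be coupled to differ in at most $C$ places on average. So the Doob martingale of $h$ given $z_m$ has increments bounded by $C$. Azuma's inequality gives (15).

Finally, apply the coupling to the whole of $B$. By (2), the two conditional means of $F_B^\circ(X)$ given $\operatorname{par}X$ differ by at most $Ck^p\le Ck^{d/2}$. This gives (16). ∎

For a square-integrable $f=f(X)$, put
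$$I(f)=\sum_Q\mathbb E\operatorname{Var}(f\mid X\setminus X_Q,\pi_Q),\qquad I_1(f)=\sum_Q\mathbb E\operatorname{Var}\big(\mathbb E[f\mid X_Q,\pi]\mid\pi\big).$$
Given $\pi$, take the Hoeffding–Efron–Stein orthogonal decomposition [ES]
$$f-\mathbb E[f\mid\pi]=\sum_{S\ne\varnothing}f_S,$$
indexed by sets $S$ of unit cubes. Then
$$\mathbb E\operatorname{Var}(f\mid\pi)=\sum_S\mathbb Ef_S^2,\qquad I(f)=\sum_S|S|\,\mathbb Ef_S^2,\qquad I_1(f)=\sum_{|S|=1}\mathbb Ef_S^2.$$
In particular,
$$\mathbb E\operatorname{Var}(f\mid\pi)\le\tfrac12\big(I(f)+I_1(f)\big)\le I(f).\tag{17}$$

With the points outside $Q$ frozen, $G$ is the difference of two functionals with boundary conditions for $Q$. Hence $I(G)\le k^d\lambda^\gamma v(\lambda)$. By scaling,
$$\sup_{\tau,\tau'}\mathbb E\operatorname{Var}(G\mid\operatorname{par}X)=k^{2p}(\lambda k^d)^\gamma v(\lambda k^d)=k^d\lambda^\gamma v(\lambda k^d).$$
By (15), $\mathbb E\operatorname{Var}(G\mid\operatorname{par}X)\le\mathbb E\operatorname{Var}(G\mid\pi)+Ck^d$. So (17) gives
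$$v(\lambda k^d)\le v(\lambda)+C\lambda^{-\gamma}.$$
By (2), $v$ is bounded on $[1,2^d]$. It is therefore bounded on $[1,\infty)$.

Using the first inequality in (17) together with Proposition 5, we get the stronger bound
$$v(\lambda k^d)\le\tfrac12v(\lambda)+C\lambda^{-\gamma}+o(1)\qquad(k\to\infty),$$
uniformly for $\lambda$ in bounded subsets of $[1,\infty)$.

Fix $a\ge1$. For large $t$, take $k=\lfloor(t/a)^{1/d}\rfloor$ and $\lambda=t/k^d\in[a,2a]$. Then
$$v_*:=\limsup_{t\to\infty}v(t)\le\tfrac12\sup_{\lambda\ge a}v(\lambda)+Ca^{-\gamma}.$$
Letting $a\to\infty$ gives $v_*\le v_*/2$. Hence $v_*=0$. ∎

## 6. Proof of Theorem 1

Write $F^\circ=F^\circ_{[0,1]^d}$ and $\mu(t)=\mathbb EF^\circ(\mathcal P_t)$. Put
$$Y_t=t^{-\gamma/2}\big(F^\circ(\mathcal P_t)-\mu(t)\big),\qquad \widehat N_t=t^{-1/2}(|\mathcal P_t|-t).$$
If $t=\lambda k^d$, we may take $\mathcal P_t=X/k$. Then
$$Y_t=\lambda^{-\gamma/2}k^{-d/2}\big(F_B^\circ(X)-\mathbb EF_B^\circ(X)\big).$$

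### 6.1 Fourth moments

Every $t\ge1$ can be written as $\lambda k^d$ with $\lambda\in[1,2^d]$. Given $\pi$, reveal the $X_Q$ one at a time. By (2), the martingale increment of $F_B^\circ(X)$ at $Q$ is at most $C(N_Q+\mathbb E[N_Q\mid\pi])$ in absolute value. Burkholder's inequality and (16) give
$$\sup_{t\ge1}\mathbb EY_t^4<\infty.\tag{18}$$

### 6.2 The Poisson limit

Let $\Delta=F_B^\circ(X)-\sum_QF_Q^\circ(X_Q)$. With the points outside $Q$ frozen, $\Delta$ is a constant plus the difference of two functionals with boundary conditions for $Q$. By (17),
$$\mathbb E\operatorname{Var}(\Delta\mid\pi)\le k^d\lambda^\gamma v(\lambda).$$
Applying (16) to $B$ and to each of the independent unit cubes gives $\operatorname{Var}\mathbb E[\Delta\mid\pi]\le Ck^d$. Thus, for $t=\lambda k^d$,
$$\Big\|(Y_t,\widehat N_t)-k^{-d/2}\sum_Q(Y_\lambda^Q,\widehat N_\lambda^Q)\Big\|_2^2\le v(\lambda)+C\lambda^{-\gamma},\tag{19}$$
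where the summands are independent copies of $(Y_\lambda,\widehat N_\lambda)$.

Let $\Sigma(t)$ be the covariance matrix of $(Y_t,\widehat N_t)$. It is bounded on $[1,\infty)$ by (18). It is continuous, as one sees by expanding in the number of points.

Fix $a\ge1$, and let $t\to\infty$ with $k=\lfloor(t/a)^{1/d}\rfloor$. Then $\lambda\ge a$ and $\lambda\to a$. By Lyapunov's theorem, the normalized sum in (19) converges in law to $\mathcal N(0,\Sigma(a))$, and its covariance converges to $\Sigma(a)$.

By Theorem 3, the right side of (19) is arbitrarily small when $a$ is large. So $\Sigma(t)$ is Cauchy as $t\to\infty$, and $(Y_t,\widehat N_t)$ converges to the centred Gaussian law with the limiting covariance. We write this as
$$(Y_t,\widehat N_t)\Rightarrow(\alpha Z_1+\sigma Z_2,\ Z_1),\tag{20}$$
with convergence of second moments. Here $Z_1,Z_2$ are independent standard normals and $\sigma\ge0$.

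Differentiating the Poisson series gives
$$t\mu'(t)=\operatorname{Cov}(F^\circ(\mathcal P_t),|\mathcal P_t|)=(\alpha+o(1))\,t^{1-p/d}.$$
Hence $\beta=\lim t^{p/d-1}\mu(t)$ exists, and $\alpha=(1-p/d)\beta$.

### 6.3 Positivity of $\sigma$

Let $Q$ be a unit cube and $m$ a large even integer. Let $\xi_0$ consist of $m^d$ copies of the centre of $Q$. Let $\xi_1$ be a grid of $m^d$ points with spacing $1/(2m)$, at distance at least $1/4$ from $\partial Q$. Let $\omega$ be any even configuration outside the interior of $Q$.

By (2), $F(\xi_0\cup\omega)=F(\omega)$. By Lemma 2, an optimal matching of $\xi_1\cup\omega$ joins at most $C$ points of $\xi_1$ to $\omega$. Delete its edges within $\xi_1$, and add edges pairing up those exceptional points. The odd-degree vertices of the resulting graph are exactly $\omega$. By (1),
$$F(\xi_1\cup\omega)-F(\xi_0\cup\omega)\ge\tfrac12(m^d-C)(2m)^{-p}-C.$$
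Fix $m$ so that the right side is at least 3. By (2), the difference remains at least 1 when $\xi_0,\xi_1$ vary in small neighbourhoods that do not depend on $\omega$.

Take $\lambda=1$, and let $\mathbf N=(N_Q)_Q$. On the event $N_Q=m^d$, the preceding bound gives
$$\operatorname{Var}\big(\mathbb E[F_B^\circ(X)\mid X_Q,\mathbf N]\,\big|\,\mathbf N\big)\ge c_0,$$
where $c_0>0$ does not depend on $k$ or $Q$. Given $\mathbf N$, the $X_Q$ are independent, so the sum of these variances is at most $\operatorname{Var}(F_B^\circ(X)\mid\mathbf N)$. Therefore
$$\sigma^2=\lim_{k\to\infty}\operatorname{Var}(Y_{k^d}-\alpha\widehat N_{k^d})\ge\liminf_{k\to\infty} k^{-d}\,\mathbb E\operatorname{Var}(F_B^\circ(X)\mid\mathbf N)\ge c_0\,\mathbb P(N_Q=m^d)>0.$$

### 6.4 Fixed sample size

Fix $n$, and for $m\ge n$ put $y_{n,m}=n^{-\gamma/2}(L_m-\mu(n))$. For a closed set $E\subset\mathbb R$, let $E^r$ be its closed $r$-neighbourhood.

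Partition $[0,1]^d$ into $\lceil n^{1/d}\rceil^d$ equal cubes. Let $T$ count the pairs among $U_1,\dots,U_{m+2}$ that share a cube. The indicators in this count are pairwise independent. So $\operatorname{Var}T\le\mathbb ET$, and also $\mathbb ET\ge n/C$.

Condition on $U_{m+1}$ and $U_{m+2}$ sharing a cube. This leaves the law of the first $m$ points unchanged. By (2), it forces
$$|y_{n,m+2}-y_{n,m}|\le Cn^{-\gamma/2-p/d}=Cn^{-1/2}.$$
For symmetric functions of the $m+2$ points, this conditioning is the same as weighting by $T/\mathbb ET$. With $P=\mathbb P(y_{n,m+2}\in E^{C/\sqrt n})$, Cauchy–Schwarz gives
$$\mathbb P(y_{n,m}\in E)\le P+C\sqrt{P/n}\le\big(\sqrt P+C/\sqrt n\big)^2.$$
Also $|y_{n,m+1}-y_{n,m}|\le Cn^{-\gamma/2}$ by (2).

Let $0<\eta\le1$ and $r=C\eta+Cn^{-\gamma/2}$. Iterating, for every integer $m\in[n,n+\eta\sqrt n]$ we get
$$\mathbb P(y_{n,n}\in E)^{1/2}\le\mathbb P(y_{n,m}\in E^r)^{1/2}+C\eta.$$
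Given $|\mathcal P_n|=m$, the variable $Y_n$ has the law of $y_{n,m}$. Choosing $m$ to minimize the right side yields
$$\mathbb P(y_{n,n}\in E)^{1/2}\le\mathbb P\big(Y_n\in E^r\,\big|\,0\le\widehat N_n\le\eta\big)^{1/2}+C\eta.\tag{21}$$
Let $n\to\infty$ using (20), and then let $\eta\to0$. We obtain $\limsup\mathbb P(y_{n,n}\in E)\le\mathbb P(\sigma Z_2\in E)$ for every closed $E$. Hence $y_{n,n}\Rightarrow\mathcal N(0,\sigma^2)$.

It remains to prove convergence of moments. The interval $[n,n+\eta\sqrt n]$ contains at least $\eta\sqrt n$ integers, each of Poisson($n$) probability at least $1/(C\sqrt n)$. So $\mathbb P(0\le\widehat N_n\le\eta)\ge\eta/C$. Apply (21) with $E=\{y:|y|\ge x\}$, and use (18). For all large $x$, uniformly in $n$,
$$\mathbb P(|y_{n,n}|\ge x)^{1/2}\le Cx^{-2}\eta^{-1/2}+C\eta.$$
Taking $\eta=x^{-4/3}$ gives $\mathbb P(|y_{n,n}|\ge x)\le Cx^{-8/3}$. Thus the variables $y_{n,n}^2$ are uniformly integrable, so $\mathbb Ey_{n,n}\to0$ and $\operatorname{Var}y_{n,n}\to\sigma^2$.

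In particular $\mathbb EL_n-\mu(n)=o(n^{\gamma/2})$. So we may centre at $\mathbb EL_n$, and the two definitions of $\beta$ agree. Together with (20), this proves Theorem 1. ∎
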